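\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\overline{\mathbb F}_\ell}
\newcommand{\E}{\overline{\mathbb Q}_\ell}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\mr}{\mathrm}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\unip}{\mathrm{unip}}
\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] #1 \end{enumerate}}

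\begin{document}

\title[A modular correspondence for unipotent representations]
{An $\ell$-modular local Langlands correspondence \\ for unipotent representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E50; Secondary 11S37, 20C20, 20C33}

\begin{abstract}
Let $G$ be a connected reductive $p$-adic group and let $\ell \neq p$ be a prime. We prove
that every irreducible smooth $\F$-representation of $G$ is, in the Grothendieck group, a
rational linear combination of reductions of $\ell$-adic representations. Modulo parabolic
induction, the modular theory is determined by the values of ordinary characters on
$\ell$-regular elliptic elements.

When $G$ splits over an unramified extension and $\ell$ avoids some small primes, we deduce a
local Langlands correspondence for unipotent $\F$-representations. It is an explicit
isomorphism of rational Grothendieck groups. It breaks up into finite blocks, and it can be
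refined, not canonically, to a bijection. No relation between $\ell$ and the order of the
residue field is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $K$ be a finite extension of $\Q_p$, with residue field of order $q$, and let
$G = \mc G (K)$ be the group of rational points of a connected reductive $K$-group. We fix a
prime $\ell \neq p$ and study smooth representations of $G$ over $\F$, together with those
over $\E \cong \C$. An irreducible $\F$-representation is called unipotent if, for some
parahoric subgroup, its invariants under the pro-unipotent radical involve a constituent of the
reduction of a unipotent character of the finite reductive quotient. We write
$\Irr_{\F} (G)_\unip$ for the set of their isomorphism classes.

Suppose that $\mc G$ splits over an unramified extension. The unipotent representations over
$\C$ were matched with unramified enhanced L-parameters by Lusztig \cite{Lus1,Lus2} for simple
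adjoint groups, and by Solleveld \cite{Sol} in general. Both proofs pass through equivalences
with module categories of affine Hecke algebras. Modulo $\ell$ these equivalences fail in
general, because principal series acquire cuspidal constituents. The irreducible
$\F$-representations have been classified for $GL_n$ by Vign\'eras \cite{Vig2} and for its inner
forms by M\'inguez and S\'echerre \cite{MiSe}. For general groups, Lanard \cite{Lan} has split
off the unipotent part of the category, and Zhu \cite{Zhu} has developed a categorical
correspondence which also allows modular coefficients. To our knowledge, however, not even the
number of unipotent $\F$-representations in a block was known. We will determine it, and show
that it is the number predicted by the Langlands dual group.

We need some notation. Let $R$ be the absolute root system of $\mc G$, let $X^*$ and $X_*$ be the
lattices of its root datum, and let $\theta$ be the pinned automorphism by which Frobenius acts
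on the complex dual group $G^\vee$. We impose the following condition.
\begin{itemize}
\item[(H)] The prime $\ell$ is good for $R$, it does not divide the order of $\theta$, and the
groups $X^* / \Z R$ and $X_* / \Z R^\vee$ have no $\ell$-torsion.
\end{itemize}
This allows every $\ell \neq p$ for inner forms of $GL_n$, every odd $\ell \neq p$ for unitary,
symplectic and special orthogonal groups, and every $\ell \geq 7$ with $\ell \neq p$ for
absolutely simple exceptional groups.

Let $\Phi_{\nr,e}(G)$ be the set of equivalence classes of $G$-relevant unramified enhanced
L-parameters, and let $\pi (\phi,\rho)$ be the unipotent representation attached to
$(\phi,\rho) \in \Phi_{\nr,e}(G)$ in \cite{Sol}. The image of Frobenius under $\phi$ is a
semisimple element $s_\phi$ of $G^\vee \rtimes \langle \theta \rangle$. Over $\F$ the semisimple
elements are precisely those of finite order prime to $\ell$. Accordingly, our set of modular
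parameters is
\[
\Phi_{\nr,e}(G)_{\ell'} =
\{ (\phi,\rho) \in \Phi_{\nr,e}(G) : s_\phi \text{ has finite order prime to } \ell \} .
\]
For $GL_n$ it is the set of multisegments with values in $\F^\times$, as in \cite{Vig2}.

\begin{thmintro}\label{thm:A} \textup{(see Section \ref{sec:5})} \\
Assume that $\mc G$ splits over an unramified extension of $K$ and that \textup{(H)} holds.
\enuma{
\item The representations $\pi (\phi,\rho)$ with $(\phi,\rho) \in \Phi_{\nr,e}(G)_{\ell'}$ are
integral, and reduction modulo $\ell$ gives an isomorphism
\[
\Q \big[ \Phi_{\nr,e}(G)_{\ell'} \big] \longrightarrow \Q \big[ \Irr_{\F} (G)_\unip \big] ,
\qquad (\phi,\rho) \mapsto \red \, \pi (\phi,\rho) .
\]
\item This isomorphism is compatible with parabolic induction, and with twists by weakly
unramified characters of finite order prime to $\ell$.
\item Its matrix is a direct sum of finite square blocks, indexed by $\F$-valued characters of
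the centre of an integral Hecke algebra of $G$.
\item There exists a bijection
\[
\Phi_{\nr,e}(G)_{\ell'} \longrightarrow \Irr_{\F} (G)_\unip ,
\qquad (\phi,\rho) \mapsto \bar \pi (\phi,\rho) ,
\]
such that $\bar \pi (\phi,\rho)$ is a constituent of $\red \, \pi (\phi,\rho)$. Its central
character is the reduction of the one determined by $\phi$, and it is cuspidal whenever
$(\phi,\rho)$ is cuspidal.
}
\end{thmintro}

The isomorphism in part (a) is as canonical as the correspondence of \cite{Sol}. We do not claim
this for the bijection in part (d), which is extracted from the non-vanishing of a determinant.
Thus Theorem \ref{thm:A} is the $p$-adic counterpart of the basic set theorem of Geck and Hiss
\cite{GeHi}, but not yet of the unitriangularity theorem of Brunat, Dudas and Taylor \cite{BDT}.

The main obstacle is that one has to control all irreducible $\F$-representations before any
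classification is available. For a finite group this is done by Brauer's theorem that the
decomposition map is surjective. We prove a rational version of that theorem for every reductive
$p$-adic group, at every depth and for every $\ell \neq p$. To state it, let $\Lambda$ be a
discrete, torsion-free, cocompact subgroup of the centre of $G$. Any finitely many irreducible
$\F$-representations are trivial on such a subgroup. An element of $G / \Lambda$ is
$\ell$-regular if it lies in a compact subgroup of pro-order prime to $\ell$.

\begin{thmintro}\label{thm:B} \textup{(see Section \ref{sec:3})} \\
Let $\mc G$ be any connected reductive $K$-group and let $\ell \neq p$ be any prime.
\enuma{
\item In the Grothendieck group, every irreducible $\F$-representation of $G / \Lambda$ is a
$\Q$-linear combination of reductions of integral irreducible $\E$-representations of $G/\Lambda$.
\item Let $y$ be a linear combination of integral irreducible $\E$-representations of
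$G / \Lambda$. Then $\red (y)$ is a linear combination of representations induced from proper
parabolic subgroups if and only if the character of $y$ vanishes on all regular elliptic elements
that are $\ell$-regular.
}
\end{thmintro}

We are aware of earlier results of this kind for $GL_n$ and its inner forms \cite{Vig2,Dat3}, but
not for general groups.

Let us sketch the arguments and indicate their sources. The heart of the paper is Theorem
\ref{thm:2.5}: a virtual $\F$-representation whose restrictions to all stabilizers of facets
vanish is parabolically induced. Over $\C$ this goes back to Kazhdan \cite{Kaz} and Dat
\cite{Dat1}. We use the operator of Bernstein, Deligne and Kazhdan \cite{BDK} which kills induced
representations, and the second adjointness theorem of Dat, Helm, Kurinczuk and Moss \cite{DHKM}.
We also use the idea, due to He \cite{He} and Ciubotaru--He \cite{CiHe}, of sorting the cocentre
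by Newton points and examining the largest one. Traces in characteristic $\ell$ only see
multiplicities modulo $\ell$, which is not enough here. We therefore run that argument with traces
that take values in Witt vectors.

Theorem \ref{thm:B} follows by matching a Brauer character with an ordinary character on compact
elements. For Theorem \ref{thm:A} we extend the Geck--Hiss theorem to the disconnected groups
attached to facets (Section \ref{sec:4}), and we use the compatibility of the correspondence of
\cite{Sol} with parabolic induction.

Two natural questions remain open. One is whether Theorems \ref{thm:A}(a) and \ref{thm:B}(a) hold
over $\Z$. The other is whether the blocks in Theorem \ref{thm:A}(c) are unitriangular, which would
make the bijection in part (d) unique.

\section{Grothendieck groups and Levi subgroups}
\label{sec:1}

In Sections \ref{sec:1}--\ref{sec:3} there is no condition on $\mc G$ or on $\ell \neq p$. We fix
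$q^{1/2} \in \E$ and an isomorphism $\E \cong \C$ which makes it positive, and we put
$\mf o = \Z_\ell [q^{1/2}]$. The letter $C$ stands for $\F$ or $\E$, and $R_C (G)$ is the
Grothendieck group of smooth $C$-representations of finite length.

The following facts from \cite[Chapter II]{Vig1} will be used without comment. Irreducible
representations are admissible and have a central character. Over $\E$ they are defined over a
finite extension of $\Q_\ell$. Parabolic induction and Jacquet restriction are exact and preserve
finite length. An $\E$-representation $\pi$ of finite length is called integral if it has a
$G$-stable admissible lattice. Supercuspidal representations with integral central character are
integral, and integrality passes to subquotients and to induced representations. The class
$\red (\pi) \in R_{\F}(G)$ of the reduction of a lattice does not depend on the lattice, and
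$\red$ commutes with parabolic induction.

We fix a minimal parabolic subgroup with a Levi factor $M_0$, and we let $W$ be the relative Weyl
group. For a standard parabolic subgroup $P = MN$, the normalized induction and restriction
functors are denoted $I_M = I_M^G$ and $J_M = J_M^G$. Let $A_M$ be the split centre of $M$, put
$\mf a_M = X_* (A_M) \otimes \R$, and define $H_M : M \to \mf a_M$ by
$\langle \chi, H_M (m) \rangle = \mr{val} (\chi (m))$. We give $\mf a_{M_0}$ a $W$-invariant inner
product and write $\mr{pr}_M$ for the orthogonal projection onto $\mf a_M$. The geometric lemma
says that in $R_C (L)$
\begin{equation}\label{eq:geom}
J_L I_M \sigma = \sum\nolimits_w I^L_{L \cap wM} \big( w \, J^M_{w^{-1}L \cap M} \, \sigma \big) ,
\end{equation}
where $w$ runs over the minimal representatives of $W_L \backslash W / W_M$. We also need the
identity
\begin{equation}\label{eq:assoc}
I_{wM} (w \sigma) = I_M \sigma \quad \text{in } R_C (G), \text{ whenever } M \text{ and } wM
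\text{ are standard.}
\end{equation}
Over $\E$ this is \cite[Lemma 5.4]{BDK}. Over $\F$ it follows as soon as $R_{\F}(M) \otimes \Q$ is
spanned by reductions. So it will be available when we prove Theorem \ref{thm:B}(a) by induction
on $\dim \mc G$.

We call a virtual representation \emph{induced} if it is a linear combination of classes
$I_M \sigma$ with $M \neq G$. Rational coefficients are allowed, and so are coefficients in $\E$
when we extend scalars. The next construction comes from \cite[\S 5.5]{BDK}.

\begin{lem}\label{lem:1.1}
Assume \eqref{eq:assoc}. There are an operator $A$ on $R_C (G)$, which is a polynomial with integer
coefficients in the operators $I_M J_M$, and an integer $c \neq 0$, such that:
\enuma{
\item $A x = 0$ if $x$ is induced;
\item $A x - c x$ is induced for all $x$.
}
\end{lem}
\begin{proof}
Put $R^d = \sum_{\dim \mf a_M \geq d} I_M R_C (M)$ and $T_d = \sum_{\dim \mf a_L = d} I_L J_L$. By
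\eqref{eq:geom}, $T_d$ preserves every $R^{d'}$. Suppose that $\dim \mf a_M = d$. By
\eqref{eq:geom} and \eqref{eq:assoc}, $T_d I_M \sigma \in n_M I_M \sigma + R^{d+1}$, where
$n_M \geq 1$ is the number of pairs $(L,w)$ in these sums with $wM = L$. Hence
$A_d = \prod_{\dim \mf a_M = d} (T_d - n_M)$ maps $R^d$ into $R^{d+1}$. Let $A$ be the composite of
the $A_d$ with $\dim \mf a_G < d \leq \dim \mf a_{M_0}$, applied in increasing order of $d$. Then
(a) holds, and (b) holds with $c = \pm \prod_{M \neq G} n_M$.
\end{proof}

Let $\mf f$ be a facet of the semisimple Bruhat--Tits building. Its stabilizer $G_{\mf f}$ is open
and compact modulo the centre. For an open normal pro-$p$ subgroup $U$ of $G_{\mf f}$, the exact
functor $\pi \mapsto \pi^U$ sends $x \in R_C (G)$ to a virtual finite dimensional representation
$x^U$ of $G_{\mf f} / U$. We write $\res (x)$ for the family of all these $x^U$.

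Let $U_{\mf f}^{(e)}$, for $e \geq 0$, be the groups of Schneider and Stuhler \cite{ScSt}. Thus
$U_{\mf f} = U_{\mf f}^{(0)}$ is the pro-unipotent radical of the parahoric subgroup
$P_{\mf f}$. We write $\res_e (x)$ for the subfamily of $\res (x)$ given by the
$U_{\mf f}^{(e)}$. An irreducible representation has \emph{level at most $e$} if its $\res_e$ is
nonzero. This holds for all large $e$.

\begin{lem}\label{lem:1.2}
Let $x \in R_{\F}(G)$ and $y \in R_{\E}(G)$ be combinations of irreducible representations of level
at most $e$.
\enuma{
\item If $\res_e (y) = 0$, then $\res (y) = 0$.
\item If the constituents of $y$ are integral and $\res_e (\red \, y) = \res_e (x)$, then
$\res (\red \, y) = \res (x)$.
}
\end{lem}
\begin{proof}
Let $\pi$ be irreducible of level at most $e$, and let $\Sigma$ be a finite convex subcomplex of
the building. By \cite[Theorem 2.4]{MeSo}, which holds over $\Z[1/p]$, the cellular chain complex
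of $\Sigma$ with coefficients $\pi^{U_{\mf f'}^{(e)}}$ is a resolution of the sum of these spaces
inside $\pi$. Given $\mf f$ and $U$, take $\Sigma$ stable under $G_{\mf f}$ and so large that this
sum contains $\pi^U$. Then
\begin{equation}\label{eq:lef}
\pi^U = \sum_{\mf f' \in G_{\mf f} \backslash \Sigma} (-1)^{\dim \mf f'} \Big(
\mr{ind}_{G_{\mf f} \cap G_{\mf f'}}^{G_{\mf f}} \big( \pi^{U_{\mf f'}^{(e)}} \otimes
\epsilon_{\mf f'} \big) \Big)^U ,
\end{equation}
where $\epsilon_{\mf f'}$ is the orientation character. One $\Sigma$ works for all constituents of
$x$ and $y$. The right hand side depends only on $\res_e (\pi)$ and commutes with reduction.
\end{proof}

\section{Traces of Hecke operators}
\label{sec:2}

Let $\mathbb W$ be the ring of Witt vectors of $\F$, with Frobenius automorphism $\Fr$ and
Teichm\"uller map $a \mapsto [a]$. For an endomorphism $h$ of a finite dimensional
$\F$-vector space we put
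\[
t(h) = \sum\nolimits_a [a] \in \mathbb W ,
\]
where $a$ runs over the eigenvalues of $h$, with multiplicities. This is additive in exact
sequences, and it satisfies $t(ab) = t(ba)$ and $t(c h) = [c] t(h)$ for $c \in \F$. It is not
additive in $h$. The defect is described by the following identity, which is familiar from the
theory of non-commutative Witt vectors \cite{Hes}.

\begin{lem}\label{lem:2.1}
For endomorphisms $a,b$ of a finite dimensional $\F$-vector space,
\[
t(a+b) = t(a) + t(b) + \sum\nolimits_{j \geq 1} \ell^j \sum\nolimits_w \Fr^{-j} \, t (w(a,b)) ,
\]
where $w$ runs over the primitive cyclic words of length $\ell^j$ in two letters.
\end{lem}
\begin{proof}
Lift $a,b$ to matrices $\tilde a, \tilde b$ over $\mathbb W$. Grouping words by cyclic
permutations gives
\[
\tr \big( (\tilde a + \tilde b)^{\ell^m} \big) = \sum\nolimits_{j=0}^m \ell^j \sum\nolimits_w
\tr \big( w (\tilde a, \tilde b)^{\ell^{m-j}} \big) .
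\]
If $\tilde b$ is divisible by $\ell$, every term except $\tr (\tilde a^{\ell^m})$ has valuation at
least $j + \ell^{m-j} \geq m+1$. So $\tr (\tilde a^{\ell^m})$ modulo $\ell^{m+1}$ depends only on
$a$. Using a triangular lift with Teichm\"uller diagonal, we see that it equals $\Fr^m t(a)$.
Substitute this in the displayed identity, apply $\Fr^{-m}$ and let $m$ grow.
\end{proof}

We treat two cases at the same time.
\begin{itemize}
\item If $C = \F$, we put $\mc O = \F$. We fix $n \geq 1$ and take $\mathbb W / \ell^n \mathbb W$
as our ring of \emph{scalars}. All functions below are read modulo $\ell^n$.
\item If $C = \E$, we put $\mc O = \mf o$ and take $\mf o$ as our ring of scalars. Here $t$ means
the ordinary trace, while $[\cdot]$ and $\Fr$ mean the identity.
\end{itemize}
For an endomorphism $h$ of a finitely generated projective smooth $\mc O G$-module $Q$, we obtain
an additive function on $R_C (G)$,
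\[
t_h (\pi) = t \big( h \, | \, \mr{Hom}_G (Q,\pi) \big) .
\]
Let $\mc T (G)$ be the span, over the scalars, of all functions $\Fr^j \circ t_h$ with $j \in \Z$.

\begin{lem}\label{lem:2.2}
$\mc T (G) \circ I_M \subset \mc T (M)$ and $\mc T (M) \circ J_M \subset \mc T (G)$.
\end{lem}
\begin{proof}
The functor $I_M$ has a left adjoint by Frobenius reciprocity. The functor $J_M$ has a left
adjoint by second adjointness, which holds over every $\Z[1/p]$-algebra
\cite[Corollary 1.3]{DHKM}. Both functors are exact and commute with direct sums. Hence their left
adjoints preserve finitely generated projective modules.
\end{proof}

Let $P = MN$ be a standard parabolic subgroup. Let $g \in M$ be compact modulo the centre of $M$,
with $\langle \alpha, H_M (g) \rangle > 0$ for all roots $\alpha$ of $A_M$ in $N$. Let $U$ be an
open pro-$p$ subgroup of $M$ normalized by $g$. We call
\[
\beta_{M,g,U} (\pi) = t \big( g \, | \, (J_M \pi)^U \big)
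\]
an \emph{elementary function}, and we call it \emph{compact} if $M = G$. In that case $g$ and $U$
fix a common point of the semisimple building, or do so after replacing $U$ by the group through
which $\pi^U$ is computed inside some $\pi^{U'}$. More precisely, $\langle g, U \rangle$ is compact
modulo the centre, so it lies in some $G_{\mf f}$, and $U$ contains an open normal subgroup $U'$ of
$G_{\mf f}$. Hence a compact elementary function depends only on $\res (\pi)$.

The next lemma builds on results of Deligne \cite{Del} and Casselman \cite{Cas}. For ordinary
traces it is a weak form of the Newton decomposition of \cite{He}.

\begin{lem}\label{lem:2.3}
$\mc T (G)$ is contained in the span of the functions $\Fr^j \circ \beta$, with $\beta$
elementary and $j \in \Z$.
\end{lem}
\begin{proof}
Let $\mc H$ be the Hecke algebra of $G$ over $\mc O$, and let $e_J \in \mc H$ be the idempotent of
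an open pro-$p$ subgroup $J$.

\emph{Step 1: small neighbourhoods.} Let $g \in G$. By \cite{Del} there is a parabolic subgroup
$P = MN$ such that $g \in M$ is compact modulo the centre of $M$ and contracts $N$. Choose a point
in the building of $M$ whose image in the semisimple building of $M$ is fixed by $g$. Let $J_r$,
for $r \geq 1$, be the Moy--Prasad subgroups of $G$ at this point \cite{MoPr}. They are normal in
$J = J_1$, and they have Iwahori decompositions $J_r = J_r^- J_r^0 J_r^+$ with respect to $P$ and
$M$. For some $\epsilon > 0$ and all $r$,
\[
g J_r^0 g^{-1} = J_r^0, \qquad g J_r^+ g^{-1} \subset J_{r + \epsilon}^+ , \qquad
g^{-1} J_r^- g \subset J_{r+\epsilon}^- .
\]
We claim that every element $h = k g$ of $J g$ is $J$-conjugate to an element of $J^0 g$.

The element $h^{-1}$ maps the compact set $JP/P = J^- P / P$ to itself, and it maps every
$J_r$-orbit $u J_r^- P / P$ into a $J_{r+\epsilon}$-orbit. So it has a fixed point $uP$ with
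$u \in J^-$. Write $k^{-1} u = u_1 b$ with $u_1 \in J^-$ and $b \in J^0 J^+$. The fixed point
condition says that $g^{-1} u_1 g = u$, and then $u^{-1} h u = b^{-1} g$. Write $b^{-1} g = n m$
with $n \in J^+$ and $m \in J^0 g$. The convergent product
$n' = n (m n m^{-1}) (m^2 n m^{-2}) \cdots$ lies in $J^+$ and satisfies $n' m n'^{-1} = n m$. This
proves the claim.

\emph{Step 2: the cocentre.} Every element of $\mc H$ is a linear combination of indicator
functions of cosets $J_r h \subset J g$, for various $g$ as in Step 1. By the claim, such a function
is congruent modulo commutators to a multiple of $b = e_{J_r} m \, e_{J_r}$ with $m \in J^0 g$.

By Jacquet's lemma, $\pi^{J_r} \to (J_M \pi)^{J_r^0}$ is surjective, and it intertwines $b$ with
$\delta_P^{1/2}(m) m$. On its kernel $b$ is nilpotent, because
$b^i v = m^i e_{m^{-i} J_r^+ m^i} v$ for $v \in \pi^{J_r}$ and the groups $m^{-i} J_r^+ m^i$ exhaust
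$N$. After conjugating $P$ to a standard parabolic subgroup, we find that $t_b$ is a scalar multiple
of an elementary function.

\emph{Step 3.} Every finitely generated projective module is a direct summand of a finite sum of
copies of some $\mr{ind}_J^G \mc O$. So we only have to consider $t_h$ for square matrices $h$ over
$\mc H$. By Step 2 we can write
\[
h = \sum\nolimits_i c_i b_i + \sum\nolimits_j (a_j a'_j - a'_j a_j) ,
\]
where $c_i \in \mc O$ and each $b_i$ is an element as in Step 2, placed in the upper left corner.
For $C = \E$ this finishes the proof.

For $C = \F$, note that $t_{a a'} + t_{- a' a} = (1 + [-1]) t_{a a'}$ and that $1 + [-1]$ is
divisible by $\ell$. Lemma \ref{lem:2.1} now gives
$t_h \in \sum_i [c_i] t_{b_i} + \ell \, \mc T (G)$. Apply this $n$ times.
\end{proof}

\begin{prop}\label{prop:2.4}
Suppose that $\tau \in \mc T (G)$ vanishes on $I_M \sigma$ for all $M \neq G$ and all $\sigma$.
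Then $\tau$ is a scalar linear combination of functions $\Fr^j \circ \beta$ with $\beta$ compact.
\end{prop}
\begin{proof}
By Lemma \ref{lem:2.3} we can write $\tau = \sum_i c_i \, \Fr^{j_i} \circ \beta_{M_i,g_i,U_i}$.
After applying a power of $\Fr$ we may assume that all $j_i \geq 0$. For $C = \E$ we take $j_i = 0$.
Put $\nu_i = \ell^{j_i} H_{M_i}(g_i)$. This is a dominant vector whose centralizer is $M_i$.

Suppose that some $M_i$ is proper. Among the $\nu_i$ with $M_i \neq G$, choose one of maximal norm.
Call it $\nu$ and let $M$ be its centralizer. It suffices to show that the terms with $\nu_i = \nu$
add up to zero, for then we can delete them and repeat the argument.

Let $Y \subset \mf a_M$ be a lattice which contains $H_M (M)$ and all vectors
$\mr{pr}_M (w^{-1} H_{M_i}(g_i))$ with $w \in W$. Each point $\xi$ of the torus
$\mr{Hom}(Y, C^\times)$ defines an unramified character $\chi_\xi = \xi \circ H_M$ of $M$. Fix an
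irreducible representation $\sigma$ of $M$. We compute $\tau$ on $I_M (\sigma \otimes \chi_\xi)$
with \eqref{eq:geom}.

Consider the term indexed by $w$ in $J_{M_i} I_M (\sigma \otimes \chi_\xi)$. Its $U_i$-invariants
form a vector space independent of $\xi$, on which $g_i$ acts by a matrix $g_i (\xi)$ that is
regular in $\xi$. Some power of $g_i$ lies in $z U_i$ with $z \in A_{M_i}$. The eigenvalues of $z$
are constants times $\xi (\mr{pr}_M (w^{-1} H_{M_i}(z)))$. Hence the eigenvalues of
\[
\xi \big( \mr{pr}_M (w^{-1} H_{M_i}(g_i)) \big)^{-1} \, g_i (\xi)
\]
lie in a finite set independent of $\xi$. Since the torus is connected, the characteristic
polynomial of this matrix is constant. Therefore the contribution of $(i,w)$ to
$\tau (I_M (\sigma \otimes \chi_\xi))$ is $[\xi (\mr{pr}_M (w^{-1} \nu_i))]$ times its contribution
at $\xi = 1$.

The functions $\xi \mapsto [\xi (y)]$, for $y \in Y$, are linearly independent. For $C = \F$ this is
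true modulo $\ell$ by Dedekind's lemma, and hence over $\mathbb W / \ell^n \mathbb W$. As
$\tau (I_M (\sigma \otimes \chi_\xi)) = 0$ for all $\xi$, the contributions with
$\mr{pr}_M (w^{-1} \nu_i) = \nu$ add up to zero.

This equation is impossible if $M_i = G$, because then $\nu_i \in \mf a_G$ while
$\nu \notin \mf a_G$. If $M_i \neq G$, it forces $w^{-1} \nu_i = \nu$, by the maximality of the norm
of $\nu$. Both $\nu_i$ and $\nu$ are dominant, so $\nu_i = \nu$, $M_i = M$ and $w = 1$. We conclude
that
\[
\sum\nolimits_{i : \nu_i = \nu} c_i \, \Fr^{j_i} \, t \big( g_i \, | \, \sigma^{U_i} \big) = 0
\]
for all irreducible $\sigma$, and hence for all $\sigma \in R_C (M)$. Now take $\sigma = J_M \pi$.
\end{proof}

\begin{thm}\label{thm:2.5}
Assume \eqref{eq:assoc} and let $A$ be as in Lemma \ref{lem:1.1}.
\enuma{
\item If $x \in R_C (G)$ and $\res (x) = 0$, then $x$ is induced.
\item If $\pi$ is an irreducible $\E$-representation with integral central character, then every
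irreducible representation which occurs in $A \pi$ is integral.
}
\end{thm}
\begin{proof}
For every $h$, the function $t_h \circ A$ lies in $\mc T (G)$ by Lemma \ref{lem:2.2}, and it
vanishes on induced representations. So Proposition \ref{prop:2.4} applies to it.

(a) We obtain $t_h (A x) = 0$ for all $h$. For $C = \F$ this holds modulo $\ell^n$ for every $n$, so
it holds in $\mathbb W$. Write $A x = \sum_i n_i \pi_i$ with distinct irreducible $\pi_i$. If
$C = \E$, all $n_i$ vanish by the linear independence of characters. If $C = \F$, the density
theorem gives an $h \in \mc H$ which acts as an idempotent of rank one on $\pi_i$ and as zero on the
other $\pi_j$. Then $n_i = t_h (Ax) = 0$ in $\mathbb W$, which has characteristic zero. Thus
$A x = 0$, and $x$ is induced by Lemma \ref{lem:1.1}(b).

(b) If $g$ is compact modulo the centre, its eigenvalues on $\pi^U$ are integral. Hence
$\tr (h \, | \, A \pi)$ is integral for every $h$ in the Hecke algebra over $\mf o$. Write
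$A \pi = \sum_i n_i \pi_i$ with $n_i \neq 0$. Let $E' \supset \mf o$ be a finite extension of
$\Q_\ell$ over which all $\pi_i$ are defined, with ring of integers $\mf o'$.

For a small open pro-$p$ subgroup $J$, let $B$ be the image of the Hecke algebra of $(G,J)$ over
$\mf o'$ in $\prod_i \mr{End}_{E'}(\pi_i^J)$. It spans this algebra, and the nondegenerate form
$\sum_i n_i \tr (a b \, | \, \pi_i^J)$ is integral on $B$. So $B$ is finitely generated over
$\mf o'$. As this holds for all small $J$, every nonzero vector of $\pi_i$ generates an admissible
$\mf o'$-lattice.
\end{proof}

\begin{cor}\label{cor:2.6}
$R_{\E}(G) \otimes \Q$ is spanned by the classes $I_M (\sigma \otimes \chi)$, where $M$ is a standard
Levi subgroup, $\sigma$ is integral and irreducible, and $\chi$ is an unramified character of $M$.
\end{cor}
\begin{proof}
Every irreducible representation is an unramified twist of some $\pi$ with integral central
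character. Now use Lemma \ref{lem:1.1}(b), Theorem \ref{thm:2.5}(b) and induction on $\dim \mc G$.
\end{proof}

\section{Lifting modular representations}
\label{sec:3}

Let $\Lambda$ be as in the introduction and put $\Gamma = G / \Lambda$. The groups
$G_{\mf f} / \Lambda$ are compact. The compact elements of $\Gamma$ form an open and closed subset,
and so do the $\ell$-regular elements. We denote the latter set by $\Gamma_{\ell'}$. In this section
we often extend the scalars of Grothendieck groups to $\E$. Theorem \ref{thm:2.5}(a) and Lemma
\ref{lem:1.2} remain valid, by linearity.

Following \cite{Dat3}, we attach a Brauer character to $x \in R_{\F}(\Gamma)$. Let $f$ be a function
on a compact open subgroup $\Gamma'$, invariant under an open normal pro-$p$ subgroup $U$ of
$\Gamma'$. We put
\[
B_x (f) = \mr{vol}(U) \sum\nolimits_g f(g) \, t (g \, | \, x^U) ,
\]
where $g$ runs over the $\ell$-regular elements of $\Gamma' / U$, and where we regard Teichm\"uller
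lifts as roots of unity in $\E$.

This does not change if we shrink $U$ to $U'$. Indeed, an element of $\Gamma' / U'$ is
$\ell$-regular if and only if its image $g \in \Gamma' / U$ is. In that case the preimage of
$\langle g \rangle$ has order prime to $\ell$, so the average of a Brauer character over $gU$ is its
value on the $U$-invariants. Hence these functionals glue to a conjugation-invariant distribution
$B_x$ on $\Gamma$, supported on $\Gamma_{\ell'}$. It determines $\res (x)$. If $y$ is integral, then
$B_{\red (y)}$ is the restriction to $\Gamma_{\ell'}$ of the character $\Theta_y$.

\begin{lem}\label{lem:3.1}
Let $\sigma$ be an irreducible $\E$-representation of a Levi subgroup $M$. Let $\chi$ be an
unramified character of $M$ such that $\sigma \otimes \chi$ is trivial on $\Lambda$. Suppose that the
central character of $\sigma$ is integral (resp. has finite order). Then there is an unramified
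character $\chi'$, integral (resp. of finite order), such that $I_M (\sigma \otimes \chi)$ and
$I_M (\sigma \otimes \chi')$ have isomorphic restrictions to every $G_{\mf f}$.
\end{lem}
\begin{proof}
The group $Y = H_M (M) \cap \mf a_G$ is a direct summand of the lattice $H_M (M)$, and it contains
$H_M (\Lambda)$ with finite index. So $\chi |_Y$ is integral (resp. has finite order), and it extends
to a character $\chi'$ of the same kind. An element of $P = MN$ which is compact modulo the centre of
$G$ has its $H_M$-value in $Y$. Now apply Mackey's formula.
\end{proof}

\begin{lem}\label{lem:3.2}
Let $x \in R_{\F}(\Gamma) \otimes \E$ and $e \geq 0$. There is an $\E$-linear combination $y$ of
integral irreducible representations of $\Gamma$, of level at most $e$, with the following property.
For every facet $\mf f$, the character of $y^{U_{\mf f}^{(e)}}$ equals the Brauer character of
$x^{U_{\mf f}^{(e)}}$ on the $\ell$-regular elements of $G_{\mf f} / \Lambda U_{\mf f}^{(e)}$, and it
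vanishes on the other elements.
\end{lem}
\begin{proof}
Let $\mc D \subset C_c^\infty (\Gamma)$ be spanned by the functions on the finite groups
$G_{\mf f} / \Lambda U_{\mf f}^{(e)}$, where $\mf f$ runs over representatives of the $G$-orbits of
facets. It is finite dimensional.

Kazhdan's density theorem \cite[Theorem 0]{Kaz} says that a function with trace zero on all
irreducible $\E$-representations is killed by all invariant distributions. The version for $\Gamma$
follows from that for $G$, by twisting with unramified characters. Hence $B_x$ vanishes on the common
kernel in $\mc D$ of all irreducible characters of $\Gamma$. So $B_x$ agrees on $\mc D$ with the
character of some $y \in R_{\E}(\Gamma) \otimes \E$.

By Corollary \ref{cor:2.6}, $y$ is a combination of classes $I_M (\sigma \otimes \chi)$ with $\sigma$
integral. Comparing central characters, we may assume that these are trivial on $\Lambda$. By Lemma
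\ref{lem:3.1} we can make them integral without changing $\res (y)$. Finally we discard the
constituents whose $\res_e$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
(a) We use induction on $\dim \mc G$. Then \eqref{eq:assoc} holds over $\F$. Let $x$ be an
irreducible $\F$-representation of $\Gamma$, of level at most $e$, and take $y$ from Lemma
\ref{lem:3.2}. Brauer characters determine classes in Grothendieck groups of finite groups, so
$\res_e (\red \, y) = \res_e (x)$. By Lemma \ref{lem:1.2} and Theorem \ref{thm:2.5}(a),
\[
x = \red (y) + \sum\nolimits_{M \neq G} I_M x_M .
\]
Comparing central characters, we may assume that the $x_M$ are trivial on $\Lambda$. Then each $x_M$
is trivial on a discrete, torsion-free, cocompact subgroup of the centre of $M$ that contains
$\Lambda$. By induction $x_M$ is a combination of reductions of integral representations that are
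trivial on $\Lambda$. Thus $x$ lies in the $\E$-span of reductions of integral representations of
$\Gamma$, and therefore in their $\Q$-span.

(b) Suppose that $\red (y)$ is induced. By part (a) for Levi subgroups,
$\red (y) = \sum_{M \neq G} \red (I_M y_M)$, where the $y_M$ are integral and trivial on $\Lambda$.
Then $\Theta_y$ agrees on $\Gamma_{\ell'}$ with a combination of induced characters, and those vanish
on regular elliptic elements.

Conversely, suppose that $\Theta_y$ vanishes on the regular elliptic elements of $\Gamma_{\ell'}$.
Choose $e$ such that all constituents of $x = \red (y)$ have level at most $e$, and let $y'$ be given
by Lemma \ref{lem:3.2}. The operations in \eqref{eq:lef} commute with extension by zero from the
$\ell$-regular elements. Hence $\Theta_{y'} = B_x$ on all compact elements of $\Gamma$.

Elliptic elements are compact in $\Gamma$, so $\Theta_{y'}$ vanishes on all regular elliptic
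elements. By \cite{Kaz} this implies that $y'$ is induced. By Corollary \ref{cor:2.6} and Lemma
\ref{lem:3.1}, there is a $y''$ which is induced from integral representations of proper Levi
subgroups and satisfies $\res (y'') = \res (y')$. Then $\res (x - \red \, y'') = 0$, and $x$ is
induced by Theorem \ref{thm:2.5}(a).
\end{proof}

From now on \eqref{eq:assoc} and Theorem \ref{thm:2.5} hold unconditionally. Theorem \ref{thm:B}(a)
also shows that every $B_x$ is the restriction to $\Gamma_{\ell'}$ of an ordinary virtual character.
So it is locally integrable and has a local character expansion at the identity.

\section{Unipotent blocks of parahoric subgroups}
\label{sec:4}

In the rest of the paper $\mc G$ splits over an unramified extension and (H) holds. Both
assumptions are inherited by Levi subgroups.

Let $\mathsf L$ be a connected reductive $\mathbb F_q$-group and put $L = \mathsf L (\mathbb F_q)$.
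Let $\mr{Uch}(L)$ be the set of unipotent characters, and let $\mr{IBr}^u (L)$ be the set of
irreducible Brauer characters in the $\ell$-blocks which meet $\mr{Uch}(L)$. Consider the
decomposition matrix $D = (d_{\chi \psi})$, indexed by $\mr{Uch}(L) \times \mr{IBr}^u (L)$. We use two
results about it.
\begin{itemize}
\item[(D1)] If $\ell$ is good for $\mathsf L$ and does not divide
$|Z(\mathsf L) / Z(\mathsf L)^\circ|$, then $D$ is square and invertible over $\Z$ \cite{GeHi,Gec2}.
\item[(D2)] If $\mathsf L$ is adjoint and all its simple factors have type $A$, then $D$ is
unitriangular for suitable orderings \cite{Dip,Gec1}.
\end{itemize}

Let $\tau$ be an $\mathbb F_q$-automorphism of $\mathsf L$, of finite order prime to $\ell$. Choose
extensions $\tilde \chi, \tilde \psi$ to $L \rtimes \langle \tau \rangle$ of the $\tau$-stable members
of $\mr{Uch}(L)$ and $\mr{IBr}^u (L)$. On the $\ell$-regular elements of the coset $L \tau$ we have
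\[
\tilde \chi = \sum\nolimits_{\psi = \tau (\psi)} d^\tau_{\chi \psi} \, \tilde \psi .
\]
Here $d^\tau_{\chi \psi}$ is a sum of $d_{\chi \psi}$ roots of unity, whose orders divide the order of
$\tau$. Up to rescaling rows and columns, the matrix $D^\tau = (d^\tau_{\chi \psi})$ does not depend on
the extensions.

For a facet $\mf f$, write $L_{\mf f} = P_{\mf f} / U_{\mf f} = \mathsf L_{\mf f}(\mathbb F_q)$ and
$N_{\mf f} = G_{\mf f} / \Lambda U_{\mf f}$. Let $\Omega$ be the image of the Kottwitz homomorphism of
$G$. Then $L_{\mf f}$ is normal in the finite group $N_{\mf f}$, and $N_{\mf f} / L_{\mf f}$ embeds in
the finite abelian group $\Omega / \Lambda$.

\begin{lem}\label{lem:4.1}
Let $\tau \in N_{\mf f}$ have order prime to $\ell$. Then the matrix $D^\tau$ for $\mathsf L_{\mf f}$ is
square and invertible.
\end{lem}
\begin{proof}
The root system $R_{\mf f}$ of $\mathsf L = \mathsf L_{\mf f}$ has a basis consisting of the gradients of
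some simple affine roots. Since $\ell$ is good for $R$, it is good for $R_{\mf f}$, and
$\Z R / \Z R_{\mf f}$ has no $\ell$-torsion. By (H), $X^* / \Z R_{\mf f}$ has no $\ell$-torsion either.
So (D1) applies to $\mathsf L$ and to $\mathsf L_\ad$.

Pullback along $L \to L_\ad = \mathsf L_\ad (\mathbb F_q)$ is a bijection on unipotent characters. By
(D1) it gives an isomorphism $\Z \, \mr{IBr}^u (L_\ad) \to \Z \, \mr{IBr}^u (L)$. The image of $L$ is
normal in $L_\ad$. By Clifford theory, the pullbacks of two simple modules are therefore proportional
or disjoint. It follows that pullback is a bijection on $\mr{IBr}^u$. These bijections commute with
$\tau$, so we may replace $\mathsf L$ by $\mathsf L_\ad$.

The decomposition of $\mc G_\ad$ into $K$-simple factors $\mc G_i$ gives a $\tau$-stable decomposition
$\mathsf L_\ad = \prod_i \mathsf L_i$. The matrix $D^\tau$ is the tensor product of the matrices for the
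$\mathsf L_i$, so we consider one factor at a time.

Suppose that $\mc G_i$ has type $A$. Then (D2) applies to $\mathsf L_i$. The bijection between rows and
columns given by the diagonal of $D$ is the only one along which all entries are nonzero, so it commutes
with $\tau$. Hence $D^\tau$ is triangular, with roots of unity on the diagonal.

Suppose that $\mc G_i$ has another type. Then the image of the Kottwitz homomorphism of $\mc G_i (K)$ has
order at most $4$, so it is an $r$-group for some prime $r$. The parahoric subgroup acts on
$\mathsf L_i$ through $L_i$. Hence the $r'$-part of $\tau$ acts as an element of $L_i$. Replacing $\tau$
by its $r$-part only rescales $D^\tau$, so we may assume that the order of $\tau$ is a power of $r$.

Then $d^\tau_{\chi \psi} \equiv d_{\chi \psi}$ modulo a prime above $r$. The integer matrices $D$ and
$D^{-1}$ are $\tau$-invariant, and every nontrivial $\tau$-orbit has size divisible by $r$. So their
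submatrices on the $\tau$-fixed indices are mutually inverse modulo $r$. In particular $D^\tau$ is square
and $\det D^\tau \neq 0$.
\end{proof}

Let $\mc C_{\mf f}$ be the span of the irreducible characters of $N_{\mf f}$ which lie over
$\mr{Uch}(L_{\mf f})$. Let $\mc C_{\mf f}^\natural \subset \mc C_{\mf f}$ consist of the functions which
vanish on every $L_{\mf f}$-coset whose order in $N_{\mf f} / L_{\mf f}$ is divisible by $\ell$. Let
$\mc B_{\mf f}$ be the span of the irreducible Brauer characters of $N_{\mf f}$ which lie over
$\mr{IBr}^u (L_{\mf f})$.

\begin{prop}\label{prop:4.2}
\enuma{
\item Restriction to $\ell$-regular elements is a bijection $\mc C_{\mf f}^\natural \to \mc B_{\mf f}$.
\item Extend $b \in \mc B_{\mf f}$ by zero to $N_{\mf f}$, and project it orthogonally onto
$\mc C_{\mf f}$. This defines an injection $\mc B_{\mf f} \to \mc C_{\mf f}^\natural$.
}
\end{prop}
\begin{proof}
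(a) A coset of order prime to $\ell$ contains an element $\tau$ of order prime to $\ell$, and the other
cosets contain no $\ell$-regular elements. Both spaces are direct sums over the cosets $L_{\mf f} \tau$ of
the first kind. The summands are the $N_{\mf f}$-invariants in the span of the $\tilde \chi$, resp. the
$\tilde \psi$, on that coset. Now apply Lemma \ref{lem:4.1}.

(b) The projection is convolution with an idempotent supported on $L_{\mf f}$. So it preserves vanishing
on a coset, and its image lies in $\mc C_{\mf f}^\natural$. By (a), $b$ is the restriction of some
$b' \in \mc C_{\mf f}$. If $b$ projects to zero, then
$\langle b, b \rangle = \langle b, b' \rangle = 0$, so $b = 0$.
\end{proof}

\section{A local Langlands correspondence modulo $\ell$}
\label{sec:5}

Let $R^u_C (G) \subset R_C (G) \otimes \Q$ be the span of the unipotent irreducible representations. We
use the following facts, which over $\F$ are due to Lanard \cite{Lan} and over $\E$ to Lusztig
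\cite{Lus1} and Moy--Prasad \cite{MoPr}. If $\pi$ is irreducible and unipotent, then for every $\mf f$ all
constituents of $\pi^{U_{\mf f}}$ lie in $\mr{IBr}^u (L_{\mf f})$, resp. $\mr{Uch}(L_{\mf f})$. If $\pi$ is
not unipotent, none of them do. The projections onto $R^u_C$ commute with parabolic induction. In
particular, $\red$ sends integral unipotent representations to $R^u_{\F}(G)$.

By \cite[Theorem 1(i)]{Sol}, $\pi (\phi,\rho)$ is the Langlands quotient of a standard module. This
standard module is induced from a positive twist of the tempered representation attached to the bounded
part of $\phi$. Let $R_\phi (G)$ be the $\Q$-span of the standard modules with parameter $\phi$. Then
\[
R^u_{\E}(G) = \bigoplus\nolimits_\phi R_\phi (G) .
\]
If $\phi$ is bounded, the $\pi (\phi,\rho)$ themselves form a basis of $R_\phi (G)$. We define
\[
R_{\ell'}(G) = \bigoplus\nolimits_{\phi \, : \, s_\phi \text{ has finite order prime to } \ell}
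R_\phi (G) .
\]
Our goal is to show that $\red : R_{\ell'}(G) \to R^u_{\F}(G)$ is bijective. Recall that an element $z$ of
$Z(G^\vee)^\theta$ determines a weakly unramified character $\chi_z$ of $G$, that is, a character of
$\Omega$. It is unramified if $z$ lies in the identity component.

\begin{lem}\label{lem:5.1}
\enuma{
\item $\chi_z \otimes R_\phi (G) = R_{z \phi}(G)$.
\item If $\phi$ is a parameter for $M$, then $I_M R_\phi (M) \subset R_\phi (G)$. Equality holds if
$Z_{G^\vee}(\phi) \subset M^\vee$.
\item If $s_\phi$ has finite order, then $\pi (\phi,\rho)$ is integral and its central character has finite
order.
}
\end{lem}
\begin{proof}
The letters below refer to the parts of \cite[Theorem 1]{Sol}.

(a) This follows from parts (b) and (i).

(b) Suppose first that $\phi$ is bounded. By part (h), $I_M$ is described by induction of enhancements,
along the injection of \cite[Theorem 7.10]{AMS} between the relevant summands of the group algebras of the
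component groups. That injection is bijective if $Z_{G^\vee}(\phi) \subset M^\vee$.

In general, let $Q^\vee$ be the centralizer in $G^\vee$ of the hyperbolic part of $s_\phi$, and let $Q$ be the
corresponding Levi subgroup. The standard modules for $G$ are induced from $Q$, and those for $M$ are induced
from $M \cap Q$. Apply the bounded case to $M \cap Q \subset Q$, and use induction in stages and
\eqref{eq:assoc}.

(c) The statement about the central character follows from part (c). By part (g) and \cite[\S 7]{AMS}, the
supercuspidal support of $\pi (\phi,\rho)$ has a parameter which sends Frobenius to $s_\phi \, h (q^{1/2})$,
for a cocharacter $h$ commuting with $s_\phi$. So the values of its central character are products of roots
of unity and powers of $q^{1/2}$. Hence it is integral, and so is $\pi (\phi,\rho)$.
\end{proof}

Let $S \subset G^\vee$ be a torus which commutes with the image of $\phi$ and with $Z_{G^\vee}(\phi)$. After
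conjugation, $Z_{G^\vee}(S)$ is the dual group of a standard Levi subgroup $M$ of $G$, and
$S \subset (Z(M^\vee)^\theta)^\circ$. Here $M$ is relevant because $\phi$ is. Lemma \ref{lem:5.1} gives
\begin{equation}\label{eq:levi}
R_\phi (G) = I_M \big( \chi_z \otimes R_{z^{-1} \phi}(M) \big) \qquad \text{for all } z \in S .
\end{equation}

\begin{lem}\label{lem:5.2}
\enuma{
\item If $s_\phi$ has finite order, then $\red \, R_\phi (G) \subset \red \, R_{\ell'}(G)$.
\item Let $y \in R^u_{\E}(G)$ be trivial on $\Lambda$. There is an integral $y' \in R^u_{\E}(G)$ with
$\res (y') = \res (y)$ and $\red (y') \in \red \, R_{\ell'}(G)$.
}
\end{lem}
\begin{proof}
(a) Write $s_\phi = z s'$, where $z$ is the $\ell$-part. By (H), $z$ lies in $G^\vee$, its centralizer
$M^\vee$ is a connected Levi subgroup, and $z \in Z(M^\vee)^\circ$; compare \cite[Proposition 2.1]{GeHi}.

Let $S$ be the identity component of the group of $s'$-fixed points of $Z(M^\vee)^\circ$. Let $m$ be the
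order of $s'$. The norm map for $\langle s' \rangle$ sends $Z(M^\vee)^\circ$ into $S$, and it sends $z$ to
$z^m$. As $m$ is prime to $\ell$, we get $z \in S$. Hence $Z_{G^\vee}(S) = M^\vee$, and \eqref{eq:levi}
applies. The character $\chi_z$ has $\ell$-power order, so its reduction is trivial. Therefore
\[
\red \, R_\phi (G) = \red \, I_M R_{z^{-1} \phi}(M) \subset \red \, R_{\ell'}(G) .
\]

(b) We may assume that $y \in R_\phi (G)$. Let $S$ be the identity component of the Zariski closure of
$\langle s_\phi \rangle$, and write $s_\phi = z s_0$ with $z \in S$ and $s_0$ of finite order. By
\eqref{eq:levi}, $y$ is a combination of classes $I_M (\chi_z \otimes \pi (z^{-1} \phi, \rho))$, which we may
take to be trivial on $\Lambda$. By Lemmas \ref{lem:5.1}(c) and \ref{lem:3.1}, we can replace $\chi_z$ by an
unramified character of finite order without changing $\res (y)$. Such a character is $\chi_{z'}$ for some
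$z' \in (Z(M^\vee)^\theta)^\circ$ of finite order. The resulting $y'$ involves only parameters that send
Frobenius to an element of finite order. Now apply Lemma \ref{lem:5.1}(c) and part (a).
\end{proof}

\begin{prop}\label{prop:5.3}
The map $\red : R_{\ell'}(G) \to R^u_{\F}(G)$ is surjective.
\end{prop}
\begin{proof}
We may extend scalars to $\E$, and we use induction on $\dim \mc G$. Let $x \in R^u_{\F}(G)$, and choose
$\Lambda$ acting trivially on its constituents. Consider two finite dimensional spaces:
\begin{itemize}
\item $\mc V$ consists of those families $\res_0 (y)$, with $y \in R^u_{\E}(G) \otimes \E$ trivial on
$\Lambda$, whose components lie in the spaces $\mc C_{\mf f}^\natural$;
\item $\mc W$ consists of all families $\res_0 (x')$, with $x' \in R^u_{\F}(G) \otimes \E$ trivial on
$\Lambda$.
\end{itemize}
By Lemma \ref{lem:5.2}(b), restriction to $\ell$-regular elements maps $\mc V$ to $\mc W$. This map is
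injective by Proposition \ref{prop:4.2}(a).

Conversely, given $x'$, apply Lemma \ref{lem:3.2} with $e = 0$, and let $y$ be the unipotent part of the
result. Then $\res_0 (y)$ is obtained from $\res_0 (x')$ by the maps of Proposition \ref{prop:4.2}(b). So
these maps give an injection $\mc W \to \mc V$. Comparing dimensions, we see that $\mc V \to \mc W$ is
bijective.

By Lemma \ref{lem:5.2}(b) again, there is a $y \in R_{\ell'}(G) \otimes \E$ with
$\res_0 (\red \, y) = \res_0 (x)$. Unipotent representations have level $0$. So $x - \red (y)$ is induced, by
Lemma \ref{lem:1.2} and Theorem \ref{thm:2.5}(a). Projecting onto unipotent parts, we find
\[
x - \red (y) \in \sum\nolimits_{M \neq G} I_M R^u_{\F}(M) \otimes \E .
\]
We conclude by the induction hypothesis and Lemma \ref{lem:5.1}(b).
\end{proof}

\begin{lem}\label{lem:5.4}
Let $y \in R_{\ell'}(G)$. If $\red (y)$ is induced, then $y \in \sum_{M \neq G} I_M R_{\ell'}(M)$.
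\end{lem}
\begin{proof}
By Proposition \ref{prop:5.3} for the Levi subgroups, we can subtract an element of
$\sum_{M \neq G} I_M R_{\ell'}(M)$ and assume that $\red (y) = 0$. By Lemma \ref{lem:5.1}(c) we can choose
$\Lambda$ acting trivially on the constituents of $y$. Let $X$ be the group of characters of
$\Omega / \Lambda$ of $\ell$-power order, and put
\[
y^\natural = |X|^{-1} \sum\nolimits_{\chi \in X} \chi \otimes y .
\]
Then $\red (y^\natural) = \red (y) = 0$, and the components of $\res_0 (y^\natural)$ lie in the spaces
$\mc C_{\mf f}^\natural$. Proposition \ref{prop:4.2}(a) shows that $\res_0 (y^\natural) = 0$. By Lemma
\ref{lem:1.2} and Theorem \ref{thm:2.5}(a) over $\E$, $y^\natural$ is induced.

Let $\mr{pr} : R^u_{\E}(G) \to R_{\ell'}(G)$ be the projection along the other summands $R_\phi (G)$. By Lemma
\ref{lem:5.1}(b) it commutes with parabolic induction. Hence
$\mr{pr}(y^\natural) \in \sum_{M \neq G} I_M R_{\ell'}(M)$.

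The order of $\theta$ is prime to $\ell$. So every nontrivial $\chi \in X$ equals $\chi_z$ for some $z \neq 1$
of $\ell$-power order in $Z(G^\vee)^\theta$. If $s_\phi$ has order prime to $\ell$, then $z s_\phi$ does not.
Thus $\mr{pr}(\chi \otimes y) = 0$ by Lemma \ref{lem:5.1}(a), and $\mr{pr}(y^\natural) = |X|^{-1} y$.
\end{proof}

\begin{prop}\label{prop:5.5}
The map $\red : R_{\ell'}(G) \to R^u_{\F}(G)$ is injective.
\end{prop}
\begin{proof}
By Lemma \ref{lem:5.1}(b), a tempered irreducible unipotent representation $\sigma$ of $M$ lies in
$R_{\ell'}(M)$ if and only if $I_M \sigma \in R_{\ell'}(G)$. In view of \eqref{eq:assoc}, this gives
$w R_{\ell'}(M) = R_{\ell'}(wM)$.

Put $F^d = \sum_{\dim \mf a_M \geq d} I_M R_{\ell'}(M)$. This equals $R_{\ell'}(G)$ for $d = \dim \mf a_G$, and it
is zero for large $d$. Suppose that $y \in F^d$ and $\red (y) = 0$. It suffices to show that $y \in F^{d+1}$.

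By \eqref{eq:assoc} we can write $y = \sum_M I_M y_M + y'$ with $y' \in F^{d+1}$. Here $M$ runs over
representatives of the conjugacy classes of Levi subgroups with $\dim \mf a_M = d$, and
$y_M \in R_{\ell'}(M)$ is invariant under $N_G (M) / M$. Apply $J_M$ to the equation $\red (y) = 0$. By
\eqref{eq:geom} we obtain
\[
|N_G (M) / M| \; \red (y_M) = 0
\]
modulo representations induced from proper Levi subgroups of $M$. Lemma \ref{lem:5.4}, applied to $M$, shows
that $y_M \in \sum_{L \subsetneq M} I_L^M R_{\ell'}(L)$. Hence $y \in F^{d+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
(a) The $\pi (\phi,\rho)$ with $(\phi,\rho) \in \Phi_{\nr,e}(G)_{\ell'}$ form a basis of $R_{\ell'}(G)$. So this is
the combination of Lemma \ref{lem:5.1}(c) and Propositions \ref{prop:5.3} and \ref{prop:5.5}.

(b) By Lemma \ref{lem:5.1}, the spaces $R_{\ell'}$ are stable under these operations, and $\red$ commutes with
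them.

(c) Let $J$ be an open pro-$p$ subgroup contained in $U_{\mf f}$ for all facets $\mf f$ in the closure of one
chamber. Every unipotent irreducible representation has nonzero $J$-invariants. Let $Z$ be the centre of the
Hecke algebra of $(G,J)$ over $\Z_\ell$. By \cite[Theorem 1.1]{DHKM}, that Hecke algebra is a finitely generated
$Z$-module. So for every homomorphism $\omega : Z \to \F$, there are only finitely many irreducible
$\F$-representations with nonzero $J$-invariants on which $Z$ acts through $\omega$.

If $\pi$ is integral and irreducible, $Z$ acts on $\pi^J$ by an integral character. Hence all constituents of
$\red (\pi)$ give the same $\omega$. The isomorphism in part (a) is therefore a direct sum of isomorphisms
indexed by the $\omega$, and each of them has a finite dimensional target.

(d) Each of the finite blocks in part (c) has nonzero determinant. So it admits a bijection between rows and
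columns along which all entries are nonzero. Together these bijections define $\bar \pi (\phi,\rho)$. The
central character is given by \cite[Theorem 1(c)]{Sol}. If $(\phi,\rho)$ is cuspidal, then $\pi (\phi,\rho)$ is
supercuspidal by \cite[Theorem 1(f)]{Sol}, and all constituents of its reduction are cuspidal.
\end{proof}

\begin{thebibliography}{DHKM}

\bibitem[AMS]{AMS} A.-M. Aubert, A. Moussaoui, M. Solleveld,
``Generalizations of the Springer correspondence and cuspidal Langlands parameters'',
Manuscripta Math. {\bf 157} (2018).

\bibitem[BDK]{BDK} J. Bernstein, P. Deligne, D. Kazhdan,
``Trace Paley--Wiener theorem for reductive $p$-adic groups'',
J. Analyse Math. {\bf 47} (1986).

\bibitem[BDT]{BDT} O. Brunat, O. Dudas, J. Taylor,
``Unitriangular shape of decomposition matrices of unipotent blocks'',
Ann. of Math. {\bf 192} (2020).

\bibitem[Cas]{Cas} W. Casselman, ``Characters and Jacquet modules'', Math. Ann. {\bf 230} (1977).

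\bibitem[CiHe]{CiHe} D. Ciubotaru, X. He,
``Cocenters of $p$-adic groups, III: Elliptic and rigid cocenters'', Peking Math. J. {\bf 4} (2021).

\bibitem[Dat1]{Dat1} J.-F. Dat, ``On the $K_0$ of a $p$-adic group'', Invent. Math. {\bf 140} (2000).

\bibitem[Dat2]{Dat3} J.-F. Dat,
``Un cas simple de correspondance de Jacquet--Langlands modulo $\ell$'',
Proc. London Math. Soc. {\bf 104} (2012).

\bibitem[DHKM]{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss,
``Finiteness for Hecke algebras of $p$-adic groups'', J. Amer. Math. Soc. {\bf 37} (2024).

\bibitem[Del]{Del} P. Deligne,
``Le support du caract\`ere d'une repr\'esentation supercuspidale'',
C. R. Acad. Sci. Paris {\bf 283} (1976).

\bibitem[Dip]{Dip} R. Dipper,
``On the decomposition numbers of the finite general linear groups II'',
Trans. Amer. Math. Soc. {\bf 292} (1985).

\bibitem[Gec1]{Gec1} M. Geck,
``On the decomposition numbers of the finite unitary groups in non-defining characteristic'',
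Math. Z. {\bf 207} (1991).

\bibitem[Gec2]{Gec2} M. Geck,
``Basic sets of Brauer characters of finite groups of Lie type, II'',
J. London Math. Soc. {\bf 47} (1993).

\bibitem[GeHi]{GeHi} M. Geck, G. Hiss,
``Basic sets of Brauer characters of finite groups of Lie type'',
J. reine angew. Math. {\bf 418} (1991).

\bibitem[He]{He} X. He, ``Cocenters of $p$-adic groups, I: Newton decomposition'',
Forum Math. Pi {\bf 6} (2018); ``II: Induction map'', Adv. Math. {\bf 345} (2019).

\bibitem[Hes]{Hes} L. Hesselholt,
``Witt vectors of non-commutative rings and topological cyclic homology'', Acta Math. {\bf 178} (1997).

\bibitem[Kaz]{Kaz} D. Kazhdan, ``Cuspidal geometry of $p$-adic groups'', J. Analyse Math. {\bf 47} (1986).

\bibitem[Lan]{Lan} T. Lanard, ``Sur les $\ell$-blocs de niveau z\'ero des groupes $p$-adiques'',
Compositio Math. {\bf 154} (2018).

\bibitem[Lus1]{Lus1} G. Lusztig,
``Classification of unipotent representations of simple $p$-adic groups'',
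Int. Math. Res. Notices (1995).

\bibitem[Lus2]{Lus2} G. Lusztig,
``Classification of unipotent representations of simple $p$-adic groups II'',
Represent. Theory {\bf 6} (2002).

\bibitem[MeSo]{MeSo} R. Meyer, M. Solleveld,
``Resolutions for representations of reductive $p$-adic groups via their buildings'',
J. reine angew. Math. {\bf 647} (2010).

\bibitem[MiSe]{MiSe} A. M\'inguez, V. S\'echerre,
``Repr\'esentations lisses modulo $\ell$ de $GL_m (D)$'', Duke Math. J. {\bf 163} (2014).

\bibitem[MoPr]{MoPr} A. Moy, G. Prasad,
``Jacquet functors and unrefined minimal K-types'', Comment. Math. Helv. {\bf 71} (1996).

\bibitem[ScSt]{ScSt} P. Schneider, U. Stuhler,
``Representation theory and sheaves on the Bruhat--Tits building'', Publ. Math. IH\'ES {\bf 85} (1997).

\bibitem[Sol]{Sol} M. Solleveld,
``A local Langlands correspondence for unipotent representations'', arXiv preprint, June 2018.

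\bibitem[Vig1]{Vig1} M.-F. Vign\'eras,
\emph{Repr\'esentations $\ell$-modulaires d'un groupe r\'eductif $p$-adique avec $\ell \neq p$},
Progress in Mathematics {\bf 137}, Birkh\"auser, 1996.

\bibitem[Vig2]{Vig2} M.-F. Vign\'eras,
``Correspondance de Langlands semi-simple pour $GL(n,F)$ modulo $\ell \neq p$'',
Invent. Math. {\bf 144} (2001).

\bibitem[Zhu]{Zhu} X. Zhu, ``Tame categorical local Langlands correspondence'', arXiv:2504.07482.

\end{thebibliography}

\end{document}
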